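# Cohesive phase-field fracture in linearized elasticity: the Γ-limit in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Γ-limit of cohesive phase-field fracture energies in linearized elasticity. The result holds in every dimension, for arbitrary anisotropy, with mixed boundary conditions, and with no a priori bound on the displacement. It covers both stiffness-degradation and strength-degradation models with finite strength. The limit is defined on $GBD$ and has a bulk term, a Cantor term and a cohesive surface term. For isotropic materials we show that the one-dimensional cohesive law is exact in pure shear, but can be wrong by an arbitrarily large factor in pure opening. The main tools are two substitutes for truncation of the displacement.

## 1. Introduction

### 1.1 Previous results

Conti, Focardi and Iurlano [CFI16] obtained cohesive fracture as a Γ-limit of scalar stiffness-degradation models. Alessi, Colasanto and Focardi [ACF] treated, in one dimension, a general class that contains Wu's model [Wu]. The strongest vectorial results are [CFI24] and its extension to this class by Colasanto [Co]. Both require an energy that controls the full gradient $\nabla u$.

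Applications use the symmetric gradient $e(u)$. This case is left open in [Co], which identifies the obstruction: both the lower and the upper bound rely on truncating $u$, and truncation does not preserve bounds on $e(u)$.

A second class of models degrades the strength instead of the stiffness [BMMZ, VHCD]. Γ-convergence for models of this kind is known in one dimension and in antiplane shear [DOT, MNVD]. In elasticity, a sharp-interface limit is postulated in [BMMZ].

The Γ-convergence theorems available in linearized elasticity concern brittle fracture [CC19] and surface energies with an activation threshold [FI]. There the limit strain is square integrable and the crack has finite area. Both properties fail for cohesive laws with finite strength.

We solve the linearized problem for both classes.

### 1.2 The models

Let $n\ge2$, let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain, and write $\mathcal H=\mathcal H^{n-1}$. Let $N:\mathbb R^{n\times n}_{\rm sym}\to[0,\infty)$ be convex, positively $1$-homogeneous, and positive away from $0$. The main example is $N(e)^2=\mathbb Ce:e$ for an elasticity tensor $\mathbb C$. We do not assume that $N$ is even, so tension and compression may differ.

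Let $\omega\in C([0,1];[0,\infty))$ vanish exactly at $0$, and put
$$M_\varepsilon(v)=\frac{\omega(1-v)}{4\varepsilon}+\varepsilon|\nabla v|^2,\qquad G_c=2\int_0^1\sqrt{\omega}.$$
Let $f:[0,1)\to[0,\infty)$ be continuous and non-decreasing, vanishing exactly at $0$. Set $f(1)=f(1^-)$.

**Model A (stiffness degradation, $q=2$).** Assume $f(v)^2\omega(1-v)\to\varsigma^2\in(0,\infty)$ as $v\to1$. Let $\varphi$ be continuous, bounded and non-decreasing, with $\varphi(0)=0$ and $\varphi'(0^+)=1$. The last condition is a normalization. Set
$$W_\varepsilon(e,v)=\varphi(\varepsilon f(v)^2)N(e)^2,\qquad h(e)=\inf_{\tau>0}\Big\{\varphi(1/\tau)N(e)^2+\frac{\varsigma^2\tau}4\Big\}.$$
This is the finite-strength class of [ACF], with $f$ monotone. Wu's model has $\varphi(t)=t/(1+t)$.

**Model B (strength degradation, $q=1$).** Assume that $\varsigma:=f(1)<\infty$, that $\omega$ is non-decreasing, and that $\mathbb C$ is positive definite. Set
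$$W_\varepsilon(e,v)=\min_p\big\{\tfrac12\mathbb C(e-p):(e-p)+f(v)N(p)\big\},\qquad h=W_\varepsilon(\cdot,1).$$
Here $\varsigma N$ is the support function of an arbitrary bounded convex strength domain with $0$ in its interior.

Fix $u_0\in H^1(\mathbb R^n;\mathbb R^n)$ and a relatively open, possibly empty, set $\Gamma\subset\partial\Omega$ with $\mathcal H(\overline\Gamma\setminus\Gamma)=0$. Define
$$F_\varepsilon(u,v)=\int_\Omega W_\varepsilon(e(u),v)+M_\varepsilon(v)\,dx$$
if $(u,v)\in H^1(\Omega;\mathbb R^n\times[0,1])$ and $(u,v)=(u_0,1)$ on $\Gamma$. Set $F_\varepsilon=\infty$ otherwise.

### 1.3 The limit

The bulk density is the symmetric quasiconvex envelope
$$\bar h(e)=\inf\Big\{\frac1{|D|}\int_Dh(e+e(\zeta))\,dx:\ \zeta\in C_c^\infty(D;\mathbb R^n)\Big\},$$
which is the same for every ball or cube $D$. For Wu's model and for Model B, $h$ is convex, so $\bar h=h$.

Let $V(e,v)=(f(v)N(e))^q$, with $\infty\cdot0=0$. A *profile* for $(z,\nu)\in\mathbb R^n\times S^{n-1}$ is a pair $(u,v)\in H^1_{\rm loc}(\mathbb R^n;\mathbb R^n\times[0,1])$ with two properties:

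- it is periodic in the directions of $\nu^\perp$, with some $(n-1)$-cube $R\subset\nu^\perp$ as period cell;
- for some $L$, it equals $(z,1)$ on $\{x\cdot\nu\ge L\}$ and $(0,1)$ on $\{x\cdot\nu\le-L\}$.

The cohesive law is
$$g(z,\nu)=\inf_{\text{profiles}}\ \frac1{\mathcal H(R)}\int_{R+\mathbb R\nu}V(e(u),v)+M_1(v)\,dx .$$
For $u\in GBD(\Omega)$, with Cantor part $E^cu$ (see §2.1), put
$$F(u)=\int_\Omega\bar h(e(u))\,dx+\varsigma\int_\Omega N\Big(\frac{dE^cu}{d|E^cu|}\Big)d|E^cu|+\int_{J_u}g([u],\nu_u)\,d\mathcal H+\int_\Gamma g(u_0-\operatorname{tr}u,\nu_\Omega)\,d\mathcal H .$$
A *rigid motion* is an affine map with skew-symmetric gradient.

**Theorem 1.** *The following holds for Models A and B.*

1. *Let $\varepsilon_k\to0$ and $\sup_kF_{\varepsilon_k}(u_k,v_k)<\infty$. Then $v_k\to1$ in $L^1$. There are $u\in GBD(\Omega)$, a Caccioppoli partition $(P_j)$ and rigid motions $a_k^j$ such that $u_k-\sum_ja^j_k\mathbf 1_{P_j}\to u$ a.e. along a subsequence, and*
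$$F(u)\le\liminf_kF_{\varepsilon_k}(u_k,v_k).$$
*If $(u_k)$ is bounded in measure, one can take all $a_k^j=0$.*
2. *For every $u\in GBD(\Omega)$ there are $(u_\varepsilon,v_\varepsilon)\to(u,1)$ in measure, and in $L^1$ if $u\in L^1$, with $F_\varepsilon(u_\varepsilon,v_\varepsilon)\to F(u)$.*

*Hence $F_\varepsilon$ Γ-converges, in measure and in $L^1$, to the functional equal to $F(u)$ on $GBD(\Omega)\times\{1\}$ and to $\infty$ elsewhere. Moreover $F$ attains its minimum and $\inf F_\varepsilon\to\min F$. Almost minimizers converge, in the sense of part 1, to minimizers of $F$.*

Models are calibrated in practice with the one-dimensional law
$$g_1(s)=\inf\int_{\mathbb R}(f(\beta)|\gamma'|)^q+M_1(\beta)\,dt ,$$
where $(\gamma,\beta)\in H^1_{\rm loc}(\mathbb R;\mathbb R\times[0,1])$ equals $(0,1)$ near $-\infty$ and $(s,1)$ near $+\infty$. For Model A this is the surface density of [ACF]. It predicts the surface energy $g_1(N(z\odot\nu))$.

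**Theorem 2.**

1. *The function $g$ is continuous, $c\min\{|z|,1\}\le g(z,\nu)\le g_1(N(z\odot\nu))$, and*
$$\lim_{t\downarrow0}\frac{g(tz,\nu)}t=\varsigma N(z\odot\nu),\qquad\lim_{|z|\to\infty}g(z,\nu)=G_c .$$

*Now let $N(e)^2=2\mu|e|^2+\lambda(\operatorname{tr}e)^2$ with $\mu>0$ and $\lambda\ge0$.*

2. *(Shear.) If $z\perp\nu$, then $g(z,\nu)=g_1(\sqrt\mu|z|)=g_1(N(z\odot\nu))$.*
3. *(Opening.) If $0<\sqrt\mu\,s\le\frac12$, then*
$$g(s\nu,\nu)\le C\sqrt\mu\,s\log\frac1{\sqrt\mu\,s},$$
*with $C$ independent of $\lambda,\mu,s$. In contrast, the prediction $g_1(\sqrt{\lambda+2\mu}\,s)$ tends to $G_c$ as $\lambda\to\infty$.*
4. *(Mixed mode.) Suppose that $g_1$ is the linear softening law, $g_1(s)=G_c(2s/s_c-s^2/s_c^2)$ for $s\le s_c$. Suppose that $\lambda>\sqrt3\,\mu$, which means a Poisson ratio above about $0.317$. Then $g(z,\nu)<g_1(N(z\odot\nu))$ on a non-empty open set.*

So one-dimensional calibration always gives the right strength and toughness, but not always the right softening curve.

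The proof also answers a question listed as open in [DD].

**Corollary 3.** *Every $u\in GBD(\Omega)$ agrees with a $BD$ function outside a union of balls of arbitrarily small total perimeter. In particular, $u$ is approximately differentiable almost everywhere.*

We do not treat infinite strength ($\varsigma=\infty$, or unbounded strength domains). This excludes exact non-interpenetration constraints.

### 1.4 Method

Two lemmas replace truncation.

Lemma 3.1 removes small cracks from a $GBD$ function and creates only an arbitrarily small fraction of new strain. It is an endpoint counterpart of the theorem of Cagnetti, Chambolle and Scardia [CCS], which needs $e(u)\in L^p$ with $p>1$. The proof combines the Korn–Poincaré argument of [CCF], Whitney gluing of rigid motions as in [CCI], a maximal function as in Lipschitz truncation, and De Giorgi's averaging.

Lemma 4.1 works at fixed $\varepsilon$. It uses a Riesz potential as an additional phase field to cut out the set where the displacement is uncontrolled.

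The lower bound then follows by the blow-up method of Fonseca and Müller.

## 2. Preliminaries

We use standard facts on measures, rectifiable sets and Caccioppoli partitions from [AFP], and on $BD$ from [ACD, T]. Constants $C,c$ may change from line to line.

### 2.1 The space GBD

For $\xi\in S^{n-1}$ and $y\in\xi^\perp$, write $A^\xi_y=\{t:y+t\xi\in A\}$ and $u^\xi_y(t)=u(y+t\xi)\cdot\xi$.

A measurable $u$ belongs to $GBD(A)$ [DM] if, for every $\xi$, almost all slices $u^\xi_y$ are in $BV_{\rm loc}$, and one finite measure on $A$ dominates $\int_{\xi^\perp}|Du^\xi_y|\,dy$ for all $\xi$, where jumps larger than $1$ are counted as $1$. The least such measure is $\hat\mu_u$.

This is a vector space containing $BD$. Its elements have an approximate symmetric gradient $e(u)\in L^1$, a countably rectifiable jump set $J_u$, and traces on Lipschitz boundaries. The sets $J_u^\delta=\{|[u]|\ge\delta\}$ have finite $\mathcal H$-measure [DM, DD]. We use two further results.

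**(G1)** [DD, §8]. For $u\in GBD(A)$ there is a finite matrix-valued measure
$$\hat Eu=e(u)\mathcal L^n+E^cu+[u]\odot\nu_u\,\mathcal H\llcorner(J_u\setminus J^1_u)$$
such that, for all $\xi$ and all Borel $D\subset A\setminus J_u^1$,
$$\hat Eu(D)\xi\cdot\xi=\int_{\xi^\perp}Du^\xi_y(D^\xi_y)\,dy .$$
The measure $E^cu$ is singular with respect to $\mathcal L^n$, vanishes on $\mathcal H$-σ-finite sets, and is the usual Cantor part when $u\in BD$. Taking total variations in this disintegration gives $\int|Du^\xi_y|(D^\xi_y)\,dy\le|\hat Eu|(D)$.

**(G2)** [CC, Theorem 1.1]. Let $A$ be a bounded domain and $\sup_k\hat\mu_{u_k}(A)<\infty$. Along a subsequence there are a Caccioppoli partition $(P_j)$, rigid motions $a_k^j$ and $u\in GBD(A)$ such that $u_k-\sum_ja_k^j\mathbf 1_{P_j}\to u$ a.e., and $|a^i_k-a_k^j|\to\infty$ a.e. for $i\ne j$.

### 2.2 The energy densities

**Lemma 2.1.** *In both models:*

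- **(W1)** *$W_\varepsilon$ is continuous, convex in $e$ and non-decreasing in $v$, and $0\le W_\varepsilon\le C|e|^2$. For $\eta>0$,*
$$W_\varepsilon(e+e',v)\le(1+\eta)W_\varepsilon(e,v)+C_\eta|e'|^2 .$$
- **(W2)** *$\omega(s)\le C\omega(t)$ for $s\le t$.*
- **(W3)** *$h$ and $\bar h$ are Lipschitz, and $0\le\bar h\le h\le C_*N$ with $C_*$ independent of $N$. Both $h/N$ and $\bar h/N$ tend to $\varsigma$ at infinity.*
- **(W4)** *For $t\in(0,1)$ there is $\theta(t)\in(0,1)$, with $\theta(1^-)=1$, such that*
$$W_\varepsilon(e,v)+\frac{\omega(1-v)}{4\varepsilon}\ge\theta(t)h(e)\quad\text{for }v\ge t .$$
- **(W5)** *$\varepsilon W_\varepsilon(e/\varepsilon,v)\le CV(e,v)$ and $\limsup_{\varepsilon\to0}\varepsilon W_\varepsilon(e/\varepsilon,v)\le V(e,v)$.*
- **(W6)** *For $\theta\in(0,1)$ and small $\varepsilon$ there is $t_\varepsilon\in(0,1]$ with $\omega(1-t_\varepsilon)\le C_\theta\varepsilon$ and*
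$$W_\varepsilon(e,v)\ge\theta\varepsilon^{q-1}V(e,v\wedge t_\varepsilon)-C_\theta .$$

*Proof.* The last inequality in (W1) follows from convexity and from $W_\varepsilon(te,v)\le t^2W_\varepsilon(e,v)$ for $t\ge1$. The claims on $\bar h$ follow from those on $h$ and Jensen's inequality.

In Model B we have $f(v)N-C\le W_\varepsilon\le f(v)N$ and $W_\varepsilon\ge(f(v)/\varsigma)h$. These give all remaining claims, with $t_\varepsilon=1$.

In Model A, (W2) holds because $\omega(1-v)$ is comparable to $f(v)^{-2}$ for $v\ge\frac12$. For (W3), write $h=h_0\circ N$. The function $h_0$ is non-decreasing, $h_0(t)/t^2$ is bounded and non-increasing, and $h_0(t)/t\to\varsigma$ at infinity [ACF, Proposition 2.1]. Hence $h_0(t)\le C_*t$ and $h_0$ is Lipschitz.

For (W4), test the definition of $h$ with $\tau=1/(\varepsilon f(v)^2)$. (W5) follows from $\varphi(t)\le Ct$ and $\varphi'(0^+)=1$. For (W6), following [ACF], choose $\delta$ with $\varphi(t)\ge\theta t$ on $[0,\delta]$, and let $\varepsilon f(t_\varepsilon)^2=\delta$. ∎

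**Lemma 2.2.** *The function $g_1$ is non-decreasing, $g_1(s)\le\min\{\varsigma s,G_c\}$, $g_1(s)/s\to\varsigma$ as $s\to0$, and $g_1(\infty)=G_c$. The function $g$ is upper semicontinuous, and $g(z,\nu)=g(-z,-\nu)\le g_1(N(z\odot\nu))$.*

*Proof.* Monotonicity follows by scaling $\gamma$. For $g_1\le G_c$, use almost optimal Modica–Mortola transitions, and let $\gamma$ vary on a short interval where $\beta=0$. For $g_1(s)\le\varsigma s$, take $\beta\equiv1$ in Model B. In Model A, take $\beta=1-\tau$ and $\gamma$ affine on an interval of optimal length, join $\beta$ to $1$ on unit intervals, and let $\tau\to0$.

If $m=\min\beta$, the energy is at least $2\int_0^{1-m}\sqrt\omega$. It is also at least $\sigma(m)s$, where $\sigma(m)=\inf_{[m,1)}f\sqrt{\omega(1-\cdot)}$ in Model A and $\sigma(m)=f(m)$ in Model B. Since $\sigma>0$ on $(0,1)$ and $\sigma(1^-)=\varsigma$, both limits follow.

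The symmetry of $g$ follows by subtracting $z$ from a profile. For the upper bound on $g$, note that $\gamma$ may be taken monotone, and use $u=z\gamma(x\cdot\nu)/s$ with $s=N(z\odot\nu)$.

For upper semicontinuity, take a profile of finite energy. Lower $v$ to at most $1-\tau$ on $\{|x\cdot\nu|\le L\}$ by taking its minimum with a piecewise affine function of $x\cdot\nu$. This costs $o(1)$ as $\tau\to0$ and makes $f(v)$ bounded on that slab. For $(z',\nu')$ near $(z,\nu)$, use
$$\big(u(Ox)+(z'-z)\zeta(x\cdot\nu'),\ v(Ox)\big).$$
Here $O$ is a rotation near the identity with $O\nu'=\nu$, and $\zeta$ goes smoothly from $0$ to $1$ on $[-L,L]$. The energy depends continuously on $(z',O)$. ∎

Set
$$\mathcal G_\varepsilon(u,v;D)=\int_D\varepsilon^{q-1}V(e(u),v)+M_\varepsilon(v)\,dx .$$
A change of variables gives
$$\mathcal G_{\varepsilon/r}\big(u(x_0+r\cdot),v(x_0+r\cdot);D\big)=r^{1-n}\mathcal G_\varepsilon(u,v;x_0+rD).\tag{2.1}$$
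We will often use that $M_\varepsilon(v\wedge v')$ and $M_\varepsilon(v\vee v')$ are at most $M_\varepsilon(v)+M_\varepsilon(v')$.

### 2.3 A two-point Korn–Poincaré inequality

Let $B$ be a ball of radius $r$. If $a$ is affine and $Y\subset B$ has $|Y|\ge c|B|$, then
$$\sup_B|a|\le C(c)\,r^{-n}\int_Y|a| .\tag{2.2}$$
If $\Phi\ge0$ is a function on lines and $\ell_{x,x'}$ is the line through $x$ and $x'$, polar coordinates give
$$\iint_{B\times B}\Phi(\ell_{x,x'})\,dx\,dx'\le Cr^{n+1}\sup_\xi\int_{\xi^\perp}\Phi(y+\mathbb R\xi)\,dy .\tag{2.3}$$
The next lemma isolates the argument of [CCF].

**Lemma 2.3.** *Let $u:B\to\mathbb R^n$ and $\mathcal B\subset B\times B$ be measurable, and put*
$$I=\iint_{(B\times B)\setminus\mathcal B}|(u(x)-u(x'))\cdot(x-x')|\,dx\,dx' .$$
*There are a rigid motion $a$ and a set $X\subset B$ with*
$$|X|\le Cr^{-n}|\mathcal B|,\qquad\int_{B\setminus X}|u-a|\le Cr^{-n-1}I .$$

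*Proof.* Scale to $r=1$. We may assume that $|\mathcal B|$ is small, since otherwise $X=B$ works. Let $D(x,x')$ be the integrand of $I$, set to zero on $\mathcal B$.

Choose $y_0,\dots,y_n$ at random in small fixed balls around the vertices of a simplex in $B$. By Chebyshev's inequality, some choice has all of the following properties:

- $(y_i,y_j)\notin\mathcal B$ for $i<j$;
- $X=\bigcup_i\{x:(x,y_i)\in\mathcal B\}$ has measure at most $C|\mathcal B|$;
- $\sum_{i<j}D(y_i,y_j)+\sum_i\int_BD(x,y_i)\,dx\le CI$.

The affine interpolant of $u$ at the $y_i$ has symmetric gradient at most $CI$, because its quadratic form is controlled on all edges of the simplex. So some rigid motion $a$ satisfies $|u(y_i)-a(y_i)|\le CI$ for all $i$. For $x\notin X$ we then have
$$|(u-a)(x)\cdot(x-y_i)|\le D(x,y_i)+CI .$$
The vectors $y_i-y_0$ are uniformly independent, so $|(u-a)(x)|\le C\sum_iD(x,y_i)+CI$. Integrate in $x$. ∎

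Suppose now that $u\in GBD(B)$, that $O\supset J_u^1$ is open, and that $O\cap B$ is covered by balls of radii $r_i$. Let $\mathcal B$ be the set of pairs whose segment meets $O$. By (G1) and (2.3), Lemma 2.3 gives
$$|X|\le Cr\sum_ir_i^{n-1},\qquad\int_{B\setminus X}|u-a|\le Cr\,|\hat Eu|(B\setminus O).\tag{2.4}$$
The strain inside $O$ does not appear on the right. This is essential in the next section.

## 3. Removing cracks

**Lemma 3.1.** *For each $K\in\mathbb N$ there is $C_K=C(n,K)$ with the following property. Let $u\in GBD(B_{2r})$, and let $Z\supset J^1_u$ satisfy $\mathcal H(Z)<s\le r^{n-1}/C_K$. Then there are a countable union of open balls $U=\bigcup_iB_{r_i}(x_i)\supset Z$ and $w\in BD(B_r)$ such that*
$$\sum_ir_i^{n-1}\le C_Ks,\qquad w=u\ \text{ a.e. in }B_r\setminus U,$$
$$Ew=\hat Eu\llcorner(B_r\setminus U)+e(w)\mathcal L^n\llcorner(B_r\cap U),\qquad\int_{B_r\cap U}|e(w)|\le\frac{C(n)}K|\hat Eu|(B_{2r}).$$

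*Proof.* **Step 1: nested covers.** Let $\kappa=\kappa(n)\le1/24$ be fixed in Step 2. Cover $Z$ by a union $U_0$ of open balls with $\sum r_i^{n-1}\le Cs$. Given $U_l=\bigcup_iB_{r_i}(x_i)$, put
$$\pi_l=\sum_ir_i^{n-1}\delta_{x_i},\qquad Y_l=\{x:\ \pi_l(B_\rho(x))>(\kappa\rho)^{n-1}\text{ for some }\rho>0\}.$$
The set $Y_l$ contains every ball $B_{r_i/\kappa}(x_i)$. By Vitali's lemma, $Y_l$ is contained in a union $U_{l+1}$ of open balls with $\pi_{l+1}(\mathbb R^n)\le(5/\kappa)^{n-1}\pi_l(\mathbb R^n)$.

The sets $U_l$ increase, so some $l<K$ satisfies
$$|\hat Eu|(U_{l+1}\setminus U_l)\le|\hat Eu|(B_{2r})/K .\tag{3.1}$$
Let $U=U_{l+1}$ and $d=\operatorname{dist}(\cdot,\mathbb R^n\setminus U)$. If $C_K$ is large, the radii of $U$ satisfy the required bound, and $|U|$ is so small that $d\le r$.

**Step 2: definition of $w$.** Take a Whitney cover of $U$ by balls $B^j=B_{\ell_j}(y_j)$ with $\ell_j=d(y_j)/20$, such that the balls $4B^j$ have bounded overlap. Take a partition of unity $\psi_j\in C^\infty_c(2B^j)$ with $|\nabla\psi_j|\le C/\ell_j$. We use only those $j$ for which $2B^j$ meets $B_r$. For these, $3B^j\subset U\cap B_{2r}$.

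Choose $p\notin U$ with $|p-y_j|=20\ell_j$. Then $p\notin Y_l$. If a ball $B_{r_i}(x_i)$ of $U_l$ meets $3B^j$, then
$$r_i/\kappa\le|p-x_i|\le23\ell_j+r_i .$$
Hence $r_i\le\ell_j$ and $x_i\in4B^j$. Also $\pi_l(4B^j)\le\pi_l(B_{24\ell_j}(p))\le(24\kappa\ell_j)^{n-1}$.

Apply (2.4) in $3B^j$ with $O=U_l$. We obtain rigid motions $a_j$ and sets $X_j$ with
$$|X_j|\le C\ell_j\pi_l(4B^j)\le C\kappa^{n-1}\ell_j^n,\qquad\int_{3B^j\setminus X_j}|u-a_j|\le C\ell_j|\hat Eu|(3B^j\setminus U_l).\tag{3.2}$$
If $2B^j$ meets $2B^{j'}$, the two radii are comparable, and $3B^j\cap3B^{j'}$ contains a ball of radius $\ell_j\wedge\ell_{j'}$. Fix $\kappa$ so that $X_j\cup X_{j'}$ fills at most half of this ball. By (2.2),
$$\int_{3B^j}|a_j-a_{j'}|\le C\ell_j|\hat Eu|\big((3B^j\cup3B^{j'})\setminus U_l\big).$$
Define $w=\sum_j\psi_ja_j$ in $B_r\cap U$, and $w=u$ in $B_r\setminus U$. On $2B^j\cap B_r$ we have $e(w)=\sum_{j'}(a_{j'}-a_j)\odot\nabla\psi_{j'}$. Summing over $j$ and using (3.1) gives the bound on $\int_{B_r\cap U}|e(w)|$.

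**Step 3: no jump is created on $\partial U$.** By (3.2), as $t\to0$,
$$\frac1t\int_{B_r\cap\{0<d<t\}}|w-u|\wedge1\ \le\ C\,(|\hat Eu|+\pi_l)(\{0<d<2t\})\ \longrightarrow\ 0 .\tag{3.3}$$
Fix $\xi$. Since $\pi_{l+1}$ is finite, almost every line in direction $\xi$ meets only finitely many balls of $U$. So $(B_r\cap U)^\xi_y$ is a finite union of open intervals, and $(w-u)^\xi_y$ has bounded variation on each of them.

Consider an endpoint of such an interval that lies inside $(B_r)^\xi_y$. The points of the interval within distance $t$ of it satisfy $0<d<t$. By (3.3) and Fatou's lemma, for almost every $y$ the one-sided limit of $(w-u)^\xi_y$ at every such endpoint is zero. Therefore
$$Dw^\xi_y=Du^\xi_y\llcorner(B_r\setminus U)^\xi_y+\big(e(w)\xi\cdot\xi\big)\,\mathcal L^1\llcorner(B_r\cap U)^\xi_y .$$
In particular, $\int|Dw^\xi_y|\,dy$ is bounded uniformly in $\xi$. By (2.3) and Lemma 2.3 with $\mathcal B=\emptyset$, we get $w\in L^1(B_r)$. Integrating the last identity in $y$ and using (G1) gives the formula for $Ew$. ∎

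## 4. From convergence in measure to the cell problem

For $b\in H^1$ with $b\ge0$, put
$$\operatorname{cost}_\varepsilon(b)=\int_{\{0<b<3\}}\varepsilon^{-1}+\varepsilon|\nabla b|^2\,dx .$$
This quantity is subadditive under maxima. It will bound the energy needed to detach the set $\{b\ge3\}$ by a diffuse crack. For a set $T$, let
$$b_T=(3-\operatorname{dist}(\cdot,T)/\varepsilon)^+ .$$
If $T$ is a ball of radius $r\ge\varepsilon$, then $\operatorname{cost}_\varepsilon(b_T)\le Cr^{n-1}$.

**Lemma 4.1.** *Let $A$ be bounded and open, let $S\subset A$ be compact, and let $\varepsilon_k\to0$. Let $(u_k,v_k)$ be locally Lipschitz in $A$, with $u_k\to0$ in measure and $\mathcal G_{\varepsilon_k}(u_k,v_k;A)\to0$. Then for large $k$ there are $b_k\in H^1$, non-negative and compactly supported in $A$, with*
$$\operatorname{cost}_{\varepsilon_k}(b_k)\to0,\qquad\int_{S\cap\{b_k<3\}}|u_k|^q\to0 .$$

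*Proof.* We drop the index $k$ and write $\mathcal G=\mathcal G_\varepsilon(u,v;A)$. Let $r_0=\frac13\operatorname{dist}(S,\partial A)$, and set
$$\alpha=(\tfrac34-v)^+,\qquad\gamma=|e(u)|\mathbf 1_{\{v>1/2\}},\qquad\rho=\frac\alpha\varepsilon+|\nabla\alpha|+(q-1)\gamma .$$
We replace $\rho$ by zero outside the $r_0$-neighbourhood of $S$. Then
$$\int_A\gamma+\int(\rho+\varepsilon\rho^2)\le C\mathcal G.\tag{4.1}$$
For the terms with $\alpha$, use that $\omega(1-v)\ge c$ where $\alpha>0$. For $\gamma$, use $f(v)\ge f(\frac12)$. In Model A, use also
$$\varepsilon f^2N^2+\frac{\omega}{4\varepsilon}\ge f\sqrt\omega\,N\ge cN\quad\text{on }\{\tfrac12<v<1\},$$
and the fact that $e(u)=0$ a.e. on $\{v=1\}$.

**Step 1: construction of $b$.** Let $\kappa=\kappa(n)$ be small. Consider all balls $B_r(x)$ with $x\in S$, $\varepsilon\le r\le r_0$ and $\int_{B_r(x)}\rho>\kappa r^{n-1}$. By Vitali's lemma they are covered by finitely many balls $T_i$, of radii $r_i\ge\varepsilon$ and centred in $S$, with $\sum r_i^{n-1}\le C\mathcal G$.

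For the scales below $\varepsilon$, let $\mathcal K_\varepsilon(x)=|x|^{1-n}\zeta(x/\varepsilon)$, where $\zeta\in C_c^\infty(B_2;[0,1])$ equals $1$ on $B_1$. The Fourier transform of $|x|^{1-n}$ is a multiple of $|\xi|^{-1}$. Hence $|\widehat{\mathcal K_\varepsilon}(\xi)|\le C\min\{\varepsilon,|\xi|^{-1}\}$, and Plancherel's theorem gives
$$\varepsilon^{-1}\|\mathcal K_\varepsilon*\rho\|_2^2+\varepsilon\|\nabla(\mathcal K_\varepsilon*\rho)\|_2^2\le C\varepsilon\|\rho\|_2^2\le C\mathcal G .$$
Let $b$ be the maximum of the functions $b_{T_i}$ and of $(4\kappa^{-1}\mathcal K_\varepsilon*\rho-1)^+$. Then $\operatorname{cost}_\varepsilon(b)\le C\mathcal G$, and $b$ has compact support in $A$ for large $k$.

**Step 2: estimates at all scales.** Fix $x\in S$ with $b(x)<3$, and write $B_r=B_r(x)$. We claim that for all $r\le r_0$,
$$\int_{B_r}\rho\le\kappa r^{n-1},\qquad\int_{B_r}\alpha\le C\kappa r^n.\tag{4.2}$$
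For $r\ge\varepsilon$, the first bound holds because $x\notin\bigcup T_i$. The second follows from $\alpha\le\varepsilon\rho$.

For $r<\varepsilon$, the first bound follows from $\mathcal K_\varepsilon*\rho(x)<\kappa$. The second follows because the averages of $\alpha$ on $B_r$ and on $B_\varepsilon$ differ by at most $C\int_{B_\varepsilon}|\nabla\alpha(y)|\,|x-y|^{1-n}dy\le C\kappa$.

**Step 3: a pointwise bound.** Let $\mathcal B$ be the set of pairs $(y,y')\in B_r\times B_r$ whose segment meets $\{v\le\frac12\}$. Such a pair satisfies $\alpha(y)+\int_{[y,y']}|\nabla\alpha|\ge\frac14$. By (2.3) and (4.2), $|\mathcal B|\le C\kappa r^{2n}$.

For almost every other pair, $|(u(y)-u(y'))\cdot(y-y')|\le2r\int_{[y,y']}\gamma$. So Lemma 2.3 gives rigid motions $a_r$ and sets $X_r$ with
$$|X_r|\le C\kappa r^n,\qquad r^{-n}\int_{B_r\setminus X_r}|u-a_r|\le C\gamma_r(x),\qquad\text{where }\gamma_r(x):=r^{1-n}\int_{B_r(x)}\gamma .$$
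For small $\kappa$, (2.2) now yields three facts:

- $|a_r(x)-a_{r/2}(x)|\le C\gamma_r(x)$;
- $a_r(x)\to u(x)$ as $r\to0$, since $u$ is locally Lipschitz;
- $a_{r_0}(x)\to0$ as $k\to\infty$, uniformly in $x$, since $u_k\to0$ in measure and $\mathcal G\to0$.

Therefore
$$|u(x)|\le o(1)+C\sum_{l\ge0}\gamma_{2^{-l}r_0}(x)\quad\text{on }S\cap\{b<3\}.$$
By Fubini's theorem and (4.1), $\int_S\gamma_r\le Cr\mathcal G$. If $q=2$, then (4.2) also gives $\gamma_r\le\kappa$ on $S\cap\{b<3\}$. In both cases the $L^q$ norm of $\gamma_r$ on this set is at most $(Cr\mathcal G)^{1/q}$. Summing over the dyadic radii completes the proof. ∎

**Proposition 4.2.** *Let $Q$ be an open unit cube centred at $0$ with two faces orthogonal to $\nu$, and let $u_*=z\mathbf 1_{\{x\cdot\nu>0\}}$. Let $\varepsilon_k\to0$, and let $(u_k,v_k)$ be Lipschitz on $\overline Q$, with $u_k\to u_*$ in measure. Suppose that*
$$\limsup_k\mathcal G_{\varepsilon_k}(u_k,v_k;D)\le\Theta\,\mathcal H(D\cap\nu^\perp)\quad\text{for all compact }D\subset\overline Q .$$
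*Then $g(z,\nu)\le\Theta$.*

*Proof.* Write $x_n=x\cdot\nu$ and $\varepsilon=\varepsilon_k$. Fix $\delta\in(0,\frac18)$, and let
$$Q'=(1-2\delta)Q,\qquad T=\{x\in Q\setminus Q':|x_n|\le\delta\}.$$
Choose $\psi,\psi'\in C_c^\infty(Q;[0,1])$ with $\psi=1$ on $Q'$ and $\psi'=1$ on $\operatorname{supp}\psi$.

Apply Lemma 4.1 to $u_k-u_*$, with $A=Q\cap\{|x_n|>\delta/2\}$ and $S=\operatorname{supp}\psi\cap\{|x_n|\ge\delta\}$. Put $b=b_k\vee b_T$. Then $\operatorname{cost}_\varepsilon(b)\le C\delta+o(1)$.

In Model B let $\tau=0$. In Model A choose $\tau$ with $\varepsilon f(1-\tau)^2=1/\delta$. In both cases, for large $k$,
$$\varepsilon^{q-1}f(1-\tau)^q\le C/\delta,\qquad\omega(\tau)/\varepsilon\le C\delta.\tag{4.3}$$
Let $\chi$ and $\beta$ be the piecewise affine functions on $[0,\infty)$ that take at $0,1,2,3$ the values $1,1,0,0$ and $1,0,0,1$ respectively, and are constant on $[3,\infty)$. Define
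$$\tilde u=\chi(b)\big(\psi u_k+(1-\psi)u_*\big),\qquad\tilde v=\min\big\{v_k\vee(1-\psi'),\ 1-\tau\psi',\ \beta(b)\big\}.$$
The jump of $(1-\psi)u_*$ lies in $T$, and $\chi(b)=0$ near $T$. So $\tilde u\in H^1(Q)$. Near the lateral faces of $Q$ the pair $(\tilde u,\tilde v)$ depends only on $x_n$. Near the top and bottom faces it equals $(z,1)$ and $(0,1)$. After extension and rescaling it is therefore a profile, and (2.1) gives
$$g(z,\nu)\le\mathcal G_\varepsilon(\tilde u,\tilde v;Q).$$

By (W2) and (4.3),
$$\int_QM_\varepsilon(\tilde v)\le\int_{Q'}M_\varepsilon(v_k)+C\int_{Q\setminus Q'}M_\varepsilon(v_k)+C\delta+o(1).$$

We turn to the elastic term. It vanishes where $1<b<2$, since $\tilde v=0$ there. It vanishes where $b\ge2$, since $\tilde u=0$ there. On $\{b\le1\}$,
$$e(\tilde u)=\psi\,e(u_k)+(u_k-u_*)\odot\nabla\psi .$$
On $\operatorname{supp}\psi$ we have $\tilde v\le v_k\wedge(1-\tau)$. Moreover $\{b\le1\}\cap\{\nabla\psi\ne0\}\subset S\cap\{b_k<3\}$. By (4.3) and Lemma 4.1, the term with $\nabla\psi$ contributes $o(1)$. Altogether,
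$$g(z,\nu)\le\mathcal G_\varepsilon(u_k,v_k;Q')+C\,\mathcal G_\varepsilon(u_k,v_k;Q\setminus Q')+C\delta+o(1),$$
with $C$ independent of $\delta$. Letting $k\to\infty$ gives $g(z,\nu)\le\Theta+C(1+\Theta)\delta$. Now let $\delta\to0$. ∎

## 5. Compactness and lower bound

We prove Theorem 1(1). Pass first to a subsequence along which the lower limit is a limit.

### 5.1 Compactness

The bound on $\int\omega(1-v_k)/\varepsilon_k$ gives $v_k\to1$ in $L^1$, and a.e. along a subsequence.

Choose a bounded domain $\Omega'\supset\Omega$ with $\Omega'\cap\partial\Omega=\Gamma$, and extend $(u_k,v_k)$ by $(u_0,1)$. By (W1), the energy density is a continuous map from $H^1$ to $L^1$. So, with errors that tend to zero in $L^1$, we may assume that $u_k$ and $v_k$ are smooth in $\Omega'$.

Let $\mathcal E_k=(W_{\varepsilon_k}(e(u_k),v_k)+M_{\varepsilon_k}(v_k))\mathcal L^n$, and assume $\mathcal E_k\overset*\rightharpoonup\mathcal E$ in $\Omega'$. Outside $\Omega$ the densities are equi-integrable. Therefore
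$$\mathcal E(\Omega\cup\Gamma)\le\lim_kF_{\varepsilon_k}(u_k,v_k).\tag{5.1}$$

Let $t\in(0,1)$ and let $A\subset\Omega'$ be open. We have $M_\varepsilon(v)\ge\sqrt{\omega(1-v)}\,|\nabla v|$. By the coarea formula, (W3) and (W4), there are regular values $t_k\in(t,\frac{1+t}2)$ of $v_k$ with
$$\mathcal H(A\cap\{v_k=t_k\})+\int_{A\cap\{v_k>t_k\}}|e(u_k)|\le C_t\big(\mathcal E_k(A)+|A|\big).\tag{5.2}$$

With $A=\Omega'$, this shows that (G2) applies to $u_k\mathbf 1_{\{v_k>t_k\}}$. We obtain $(P_j)$, $a_k^j$ and $u\in GBD(\Omega')$ with $u_k-\sum_j a_k^j\mathbf 1_{P_j}\to u$ a.e., along a subsequence.

Suppose that $(u_k)$ is bounded in measure on a subset of $P_j$ of positive measure. Then $(a_k^j)_k$ is bounded, by (2.2). This can happen for at most one $j$. For that $j$ we absorb the limit of $a_k^j$ into $u$, and so assume $a_k^j=0$. It follows that $u=u_0$ on $\Omega'\setminus\Omega$. It also follows that no rigid motions are needed if $(u_k)$ is bounded in measure on $\Omega$.

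By (5.1), it remains to prove that in $\Omega'$
$$\mathcal E\ \ge\ \bar h(e(u))\mathcal L^n+\varsigma N\Big(\frac{dE^cu}{d|E^cu|}\Big)|E^cu|+g([u],\nu_u)\,\mathcal H\llcorner J_u .$$
The three measures on the right are mutually singular, so we treat them separately. Recall that $\mathcal H$-a.e. point either has density one in some $P_j$ or lies in $\partial^*\mathcal P=\bigcup_{i\ne j}\partial^*P_i\cap\partial^*P_j$.

### 5.2 The bulk and Cantor terms

Let $m=\mathcal L^n+|E^cu|$. For $m$-a.e. $x_0$ the following properties hold as $r\to0$, where $B_r=B_r(x_0)$ and $m_r=m(B_{2r})$.

(a) The point $x_0$ has density one in some $P_j$.

(b) For some matrix $\Lambda$ and some $\Theta<\infty$,
$$|\hat Eu-\Lambda m|(B_{2r})+|\mathcal E-\Theta m|(B_{2r})+\mathcal H(J_u^1\cap B_{2r})=o(m_r).$$

(c) We have $m_r=o(r^{n-1})$. For each fixed $C'$, we have $m(U\cap B_r)=o(m_r)$, uniformly over all unions of balls $U$ with $\sum r_i^{n-1}\le C'm_r$.

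Property (b) is the Besicovitch differentiation theorem. Properties (a) and (c) use that $m$ vanishes on $\mathcal H$-σ-finite sets. For (c), note that the set where $m$ has positive upper $(n-1)$-density is $\mathcal H$-σ-finite, hence $m$-null. By Egorov's theorem, $m$-a.e. $x_0$ is an $m$-density point of a set $Y$ on which $\rho^{1-n}m(B_\rho(y))\to0$ uniformly. Then $m(B_r\setminus Y)=o(m_r)$ and $m(U\cap Y)\le o(1)\sum r_i^{n-1}$.

Since $m\ge\mathcal L^n$, there is a sequence $r\to0$ with $m_r\le Cm(B_{r/2})$ and $\mathcal E(\partial B_{2r})=0$. We use only these radii.

Fix $t\in(0,1)$, $K\in\mathbb N$ and $s\in(\frac12,1)$. Let $\psi\in C_c^\infty(B_r;[0,1])$ equal $1$ on $B_{sr}$, with $|\nabla\psi|\le2/((1-s)r)$. Below, $C$ may depend on $x_0$ and $t$, but not on $K,s,r,k$.

Choose $t_k$ by (5.2) with $A=B_{2r}$, and set
$$y_k=(u_k-a_k^j)\mathbf 1_{\{v_k>t_k\}}-u,\qquad Z_k=B_{2r}\cap\big(\{v_k=t_k\}\cup J^1_u\big).$$
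Then $J^1_{y_k}\subset Z_k$. Outside $Z_k$ we have $\hat Ey_k=e(u_k)\mathbf 1_{\{v_k>t_k\}}\mathcal L^n-\hat Eu$. For small $r$ and then large $k$,
$$\mathcal H(Z_k)+|\hat Ey_k|(B_{2r})\le Cm_r=o(r^{n-1}).$$
So Lemma 3.1 applies to $y_k$. It gives sets $U_k$ with $|U_k|=o(r^n)$ uniformly in $k$, and functions $w_k\in BD(B_r)$ with $|Ew_k|(B_r)\le Cm_r$.

We have $y_k\to0$ in measure on $P_j$. Hence there are $\delta_k\to0$ such that the sets $D_k=\{|w_k|>\delta_k\}$ satisfy $\limsup_k|D_k|=o(r^n)$. The Sobolev–Poincaré inequality in $BD$ and (2.2) give $\limsup_k\|w_k\|_{L^{n/(n-1)}(B_r)}\le Cm_r$. By Hölder's inequality on $D_k$,
$$\limsup_k\|w_k\|_{L^1(B_r)}\le o(r)\,m_r .$$

Put $e_k=e(u_k)\mathbf 1_{\{v_k>t_k\}\setminus U_k}$. We combine the last estimate with the formula for $Ew_k$ and with (b) and (c). This gives
$$E(\psi w_k)=\psi\,(e_k\mathcal L^n-\Lambda m)+\sigma_k,\qquad\limsup_k|\sigma_k|(B_r)\le\Big(\frac CK+o(1)\Big)m_r.\tag{5.3}$$
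With $\theta=\theta(t)$, (W4) gives $\theta h(e_k)\mathcal L^n\le\mathcal E_k$.

**Cantor term.** For $|E^cu|$-a.e. $x_0$ we have $|B_r|=o(m_r)$ and $\Lambda=\frac{dE^cu}{d|E^cu|}(x_0)$. The measure $E(\psi w_k)$ has total mass zero. So (5.3) and Jensen's inequality give
$$N(\Lambda)\int\psi\,dm\le\int\psi N(e_k)\,dx+C|\sigma_k|(B_r).$$
By (W3), $\theta\varsigma N\le h+C$. Let $k\to\infty$, divide by $\int\psi\,dm\ge m_r/C$, and let $r\to0$. We obtain $\theta^2\varsigma N(\Lambda)\le\Theta+C/K$. Letting $K\to\infty$ and then $t\to1$ gives $\varsigma N(\Lambda)\le\Theta$.

**Bulk term.** For $\mathcal L^n$-a.e. $x_0$ we have $|E^cu|(B_{2r})=o(r^n)$ and $\Lambda=e(u)(x_0)$. Use mollifications of $\psi w_k$ in the definition of $\bar h(\Lambda)$. Since $h$ is Lipschitz, (5.3) gives
$$|B_r|\,\bar h(\Lambda)\le\int_{B_r}h\big((1-\psi)\Lambda+\psi e_k\big)\,dx+C|\sigma_k|(B_r)+o(r^n).$$
The integral is at most $\theta^{-1}\mathcal E_k(B_r)+C(\mathcal E_k+\mathcal L^n)(B_r\setminus B_{sr})$. Letting $k\to\infty$ and then $r\to0$, we get
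$$\bar h(\Lambda)\le\Theta/\theta+C(1-s^n)+C/K .$$
Let $K\to\infty$ and $s\to1$, and finally $t\to1$.

### 5.3 Jumps inside a set of the partition

Fix $\delta>0$. Consider $\mathcal H$-a.e. point $x_0\in J_u^\delta$ that has density one in some $P_j$. Put $z=[u](x_0)$ and $\nu=\nu_u(x_0)$, and let $\Theta$ be the density of $\mathcal E$ with respect to $\mathcal H\llcorner J_u^\delta$ at $x_0$. By rectifiability,
$$r^{1-n}\mathcal E(x_0+r\,\cdot)\overset*\rightharpoonup\Theta\,\mathcal H\llcorner\nu^\perp .$$
A diagonal argument gives a subsequence and radii $r_k\to0$ with three properties:

- $\varepsilon_k/r_k\to0$;
- $r_k^{1-n}\mathcal E_k(x_0+r_k\,\cdot)\overset*\rightharpoonup\Theta\,\mathcal H\llcorner\nu^\perp$;
- $(u_k-a^j_k)(x_0+r_k\,\cdot)-u^-(x_0)\to z\mathbf 1_{\{x\cdot\nu>0\}}$ locally in measure.

By (W6), for every $\theta<1$ and every Borel set $D$,
$$\theta\,\mathcal G_{\varepsilon_k}(u_k,v_k\wedge t_{\varepsilon_k};D)\le\mathcal E_k(D)+C_\theta|D| .$$
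After the rescaling (2.1), the last term is $O(r_k)$. Proposition 4.2 therefore gives $g(z,\nu)\le\Theta/\theta$. Let $\theta\to1$, and then $\delta\to0$.

### 5.4 Jumps on the boundary of the partition

Since $g\le G_c$, it suffices to show that $\mathcal E\ge G_c\,\mathcal H\llcorner\partial^*\mathcal P$.

For $i\ne j$, the normalized differences $(a_k^i-a_k^j)/\|a_k^i-a_k^j\|$ converge along a subsequence to a non-zero rigid motion. So for a.e. $\xi$ we have $|(a_k^i-a_k^j)\cdot\xi|\to\infty$ a.e. This function is constant on lines in direction $\xi$.

Fix such a $\xi$ and a ball $A\Subset\Omega'$. For a.e. line in direction $\xi$, the integral of the energy density over its intersection with $A$ has a finite lower limit. Pass to a subsequence that attains it.

Let $p$ be a point where the line crosses $A\cap\partial^*P_i\cap\partial^*P_j$. Near $p$, the line lies in $P_i$ on one side and in $P_j$ on the other. So there are $p_1<p<p_2$, arbitrarily close to $p$, at which $v_k\to1$ and for which $|(u_k)^\xi_y(p_2)-(u_k)^\xi_y(p_1)|\to\infty$.

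By (W3) and (W4), this forces $\min_{[p_1,p_2]}v_k\to0$. Hence the integral of $M_{\varepsilon_k}(v_k)$ over $[p_1,p_2]$ is at least $G_c-o(1)$. Fatou's lemma and the area formula give
$$\mathcal E(\overline A)\ge G_c\int_{A\cap\partial^*\mathcal P}|\nu\cdot\xi|\,d\mathcal H .$$
Differentiate with respect to $\mathcal H\llcorner\partial^*\mathcal P$, and take the supremum over a countable dense set of such $\xi$. This completes the proof of Theorem 1(1). ∎

## 6. Upper bound

Fix a ball $B_\varrho\Supset\Omega$. Given $u\in GBD(\Omega)$, the function $y=(u-u_0)\mathbf 1_\Omega$ belongs to $GBD(B_{2\varrho})$, directly from the definition. We have $F(u)=\mathcal F(y)$, where
$$\mathcal F(y)=\int_\Omega\bar h(e(u_0)+e(y))\,dx+\varsigma\int N\Big(\frac{dE^cy}{d|E^cy|}\Big)d|E^cy|+\int_{J_y\cap(\Omega\cup\Gamma)}g([y],\nu_y)\,d\mathcal H .$$
Write $\mathcal F(y;\cdot)$ for the corresponding finite measure. Where two jump sets overlap, we give them the same orientation.

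We first subtract most of the jump of $y$.

**Lemma 6.1.** *Let $y\in GBD(B_{2\varrho})$ vanish outside $\Omega$. Let $\delta,\eta>0$ and $\Sigma=\{x\in J_y:\delta\le|[y]|\le1/\delta\}$. There is a finite sum*
$$w=\sum_iz_i\psi_i\mathbf 1_{E_i}\in SBV,\qquad\psi_i\in C^\infty_c(\operatorname{int}B_i;[0,1]),$$
*with disjoint closed balls $B_i$, that has the following properties.*

*(a) Each ball is interior ($B_i\subset\Omega$), Dirichlet (centred on $\Gamma$, with $B_i\cap\partial\Omega\subset\Gamma$), or free (centred on $\partial\Omega$ and disjoint from $\overline\Gamma$). In the last two cases $E_i=\Omega$.*

*(b) $\int\big|[y]\mathbf 1_\Sigma-[w]\big|\,d\mathcal H\le\eta$.*

*(c) For the balls that are not free, there are half-spaces $H_i$ with inner normals $\nu_i$ and $\overline{H_i}\cap B_i\subset\Omega$. Summing over these balls,*
$$\sum_i|z_i|\int_{E_i\triangle H_i}(\psi_i+|\nabla\psi_i|)\,dx\le\eta,$$
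$$\sum_ig(z_i,\nu_i)\,\mathcal H(\partial H_i\cap B_i)\le\int_{\Sigma\cap(\Omega\cup\Gamma)}g([y],\nu_y)\,d\mathcal H+\eta .$$

*Proof.* Let $\kappa>0$ be small. For $\mathcal H$-a.e. $x\in\Sigma$ we choose a set $E$. If $x\in\partial\Omega$, let $E=\Omega$. Otherwise let $E$ be one side of a $C^1$ hypersurface through $x$, taken from a countable family that covers $\Sigma$.

Orient $\nu=\nu_y(x)$ into $E$, and let $z=[y](x)$. By rectifiability and Lebesgue's theorem, all sufficiently small closed balls $B$ of radius $r\le1$ about $x$ are of one of the types in (a), and satisfy:

- $\partial E\cap B$ lies at distance less than $\kappa^2r$ from $x+\nu^\perp$;
- $\int_B\big|[y]\mathbf 1_\Sigma-[z\mathbf 1_E]\big|\,d\mathcal H\le\kappa r^{n-1}$;
- $\mathcal H(\partial E\cap B\setminus(1-\kappa)B)\le C\kappa r^{n-1}$ and $r^{n-1}\le C\mathcal H(\Sigma\cap B)$;
- $g(z,\nu)\,\mathcal H(B\cap(x+\nu^\perp))\le\int_{\Sigma\cap B}g([y],\nu_y)\,d\mathcal H+\kappa r^{n-1}$.

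By the Vitali–Besicovitch theorem, finitely many disjoint such balls, with centres $x_i$ and radii $r_i$, cover $\Sigma$ up to measure $\kappa$. Take $\psi_i=1$ on $(1-\kappa)B_i$, with $|\nabla\psi_i|\le2/(\kappa r_i)$. Take $H_i=\{(x-x_i)\cdot\nu_i>\kappa^2r_i\}$.

Then $|(E_i\triangle H_i)\cap B_i|\le C\kappa^2r_i^n$. All errors in (b) and (c) are at most $C_\delta\kappa(1+\mathcal H(\Sigma))$. Choose $\kappa$ small enough. ∎

*Proof of Theorem 1(2).* We make two reductions and then construct a recovery sequence. A diagonal argument gives $\limsup F_\varepsilon\le F(u)$, and part 1 gives convergence of the energies.

**Step 1: from $GBD$ to $BD$.** Let $s>0$ be small. Choose $\delta<\frac12$ with $\mathcal H(\{|[y]|>1/\delta\})<s/2$, and apply Lemma 6.1 with $\eta=s/4$. Then $\mathcal H(J^1_{y-w})<s$.

Apply Lemma 3.1 to $y-w$ with $K=1$. It gives $U=\bigcup_i B_{r_i}(x_i)$ with $\sum r_i^{n-1}\le Cs$, and $w'\in BD(B_\varrho)$. The function $\tilde y=(w+w')\mathbf 1_\Omega$ belongs to $BD(\mathbb R^n)$. Outside $U$ it has the same values, the same absolutely continuous strain and the same Cantor part as $y$.

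We check that the jumps also agree. Let $U'=\bigcup_i B_{2r_i}(x_i)$ and $\pi=\sum_i r_i^{n-1}\delta_{x_i}$. If $x\notin U'$ and $B_{r_i}(x_i)$ meets $B_\rho(x)$, then $r_i<\rho$. Hence
$$|U\cap B_\rho(x)|\le C\rho\,\pi(B_{2\rho}(x)).$$
Since $\pi$ is concentrated on a countable set, the right side is $o(\rho^n)$ for $\mathcal H$-a.e. $x$. So $y$ and $\tilde y$ have the same one-sided approximate limits at $\mathcal H$-a.e. point outside $U'$. Consequently $\mathcal F(\tilde y;\mathbb R^n\setminus U')\le\mathcal F(y)$.

Let $U''$ be a union of finitely many balls of $U'$, chosen so that
$$\mathcal F(\tilde y;U'\setminus U'')+\int_{U'\setminus U''}|\tilde y|\,dx<s .$$
By the trace theorem in $BD$, applied one ball at a time, $y_s=\tilde y\,\mathbf 1_{\mathbb R^n\setminus U''}$ belongs to $BD$. Since $g\le G_c$,
$$\mathcal F(y_s)\le\mathcal F(y)+Cs+\int_{U'}\bar h(e(u_0))\,dx .$$
As $s\to0$ we have $|U'|\to0$. So $y_s\to y$ in measure, and in $L^1$ if $y\in L^1$, and $\limsup\mathcal F(y_s)\le\mathcal F(y)$.

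This step also proves Corollary 3, since $BD$ functions are approximately differentiable a.e. [ACD].

**Step 2: from $BD$ to flat cracks.** Let $y\in BD(\mathbb R^n)$ vanish outside $\Omega$, and let $\eta>0$. Choose $\delta$ with $\int_{J_y\setminus\Sigma}|[y]|\,d\mathcal H\le\eta$, and take $w$ from Lemma 6.1. Then $p=y-w$ vanishes outside $\Omega$. Its Cantor part is $E^cy$, and the jump part of $Ep$ has mass at most $2\eta$.

Since $\Omega$ is Lipschitz, there are a finite smooth partition of unity $(\zeta_l)$ near $\overline\Omega$ and off-centre mollifiers $\rho^l_t$ at scale $t$ such that
$$p_t=\sum_l(\zeta_lp)*\rho^l_t\in C_c^\infty(\Omega).$$
We have $p_t\to p$ in $L^1$. Put $c_t=\sum_l(\zeta_lE^cy)*\rho_t^l$. Since $\sum_l\nabla\zeta_l=0$ near $\overline\Omega$,
$$\limsup_{t\to0}\|e(p_t)-e(p)-c_t\|_{L^1}\le2\eta .$$
Moreover $c_t\to0$ a.e., because $E^cy$ is singular. By Jensen's inequality, $\int N(c_t)\,dx\le\int N\big(\frac{dE^cy}{d|E^cy|}\big)d|E^cy|$.

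Let $e_*=e(u_0)+e(y)$. On $\{|c_t|\le1\}$, apply dominated convergence to $\bar h(e_*+c_t)$. The complement has measure tending to zero, and there we use $\bar h\le(\varsigma+\eta')N+C_{\eta'}$ with $\eta'>0$ arbitrary. This yields
$$\limsup_{t\to0}\int_\Omega\bar h(e_*+c_t)\,dx\le\int_\Omega\bar h(e_*)\,dx+\varsigma\int N\Big(\frac{dE^cy}{d|E^cy|}\Big)d|E^cy| .$$

For small $t$, define on $\Omega$
$$y'=y^0+\sum_{\text{not free}}z_i\psi_i\mathbf 1_{H_i},\qquad y^0=p_t+\sum_{\text{free}}z_i\psi_i .$$
The function $y^0$ is smooth and vanishes near $\overline\Gamma$. Put $e'=e(u_0)+e(y')\in L^2(\Omega)$. By Lemma 6.1(c), $\|y'-y\|_{L^1(\Omega)}\le C\eta$ and
$$\int_\Omega\bar h(e')\,dx+\sum_{\text{not free}}g(z_i,\nu_i)\,\mathcal H(\partial H_i\cap B_i)\le\mathcal F(y)+C\eta.\tag{6.1}$$

We may replace $\bar h$ by $h$ in (6.1). To do so, approximate $e'$ in $L^1$ by a function that is constant on each of finitely many disjoint cubes in $\Omega$ and zero elsewhere. On each cube, add to $y^0$ a finely rescaled periodic copy of an almost optimal test field from the definition of $\bar h$. The errors are small because $h$ and $\bar h$ are Lipschitz.

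**Step 3: the bulk phase field.** We claim that there are $v^0_\varepsilon$, equal to $1$ near $\partial\Omega$, with
$$\limsup_{\varepsilon\to0}\int_\Omega W_\varepsilon(e',v^0_\varepsilon)+M_\varepsilon(v_\varepsilon^0)\,dx\le\int_\Omega h(e')\,dx+\eta.\tag{6.2}$$
In Model B, take $v^0_\varepsilon=1$.

In Model A, (W1) and approximation in $L^2$ reduce the claim to $e'=\sum_le_l\mathbf 1_{Q_l}$, with finitely many disjoint cubes $Q_l$. Choose $\tau_l>0$ almost optimal for $h(e_l)$, and choose $\alpha_l$ with $\varepsilon f(1-\alpha_l)^2=1/\tau_l$. Then $\omega(\alpha_l)/(4\varepsilon)\to\varsigma^2\tau_l/4$.

Take $v_\varepsilon^0=1-\sum_l\alpha_l\zeta_l$, where $\zeta_l\in C_c^\infty(Q_l;[0,1])$ equals $1$ outside a subset of $Q_l$ of small measure. On that subset the integrand is at most $C(|e_l|^2+\tau_l)+o(1)$, by (W2). This proves (6.2).

**Step 4: the cracks.** For each ball that is not free, take an almost optimal profile for $(z_i,\nu_i)$, with period cell $R_i$. Rescale it by $\varepsilon$ about a point of $\partial H_i$, and call the result $(u^i_\varepsilon,v^i_\varepsilon)$. Let $D_i\supset\operatorname{supp}\psi_i$ be a ball concentric with $B_i$ and slightly smaller. Define
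$$u_\varepsilon=u_0+y^0+\sum_i\psi_iu^i_\varepsilon,\qquad v_\varepsilon=v^0_\varepsilon\wedge\min_i\Big(v^i_\varepsilon\vee\min\Big\{1,\frac{\operatorname{dist}(\cdot,D_i)}\varepsilon\Big\}\Big).$$
This pair differs from $(u_0+y',v^0_\varepsilon)$ only in slabs of width $O(\varepsilon)$ around the discs $\partial H_i\cap B_i$. These slabs are compactly contained in $\Omega$. So the boundary conditions hold, and $(u_\varepsilon,v_\varepsilon)\to(u_0+y',1)$ in $L^1$.

In the $i$-th slab, $e(u_\varepsilon)$ equals $\psi_ie(u^i_\varepsilon)$ plus a remainder whose $L^2$ norm on the slab tends to zero. By (W1) the remainder can be neglected, and
$$W_\varepsilon(\psi_ie(u_\varepsilon^i),v_\varepsilon)\le W_\varepsilon(e(u^i_\varepsilon),v^i_\varepsilon)\,\mathbf 1_{D_i}.$$
The cut-off of $v_\varepsilon^i$ adds at most $C/\varepsilon$ to the integrand, on a set of volume $o(\varepsilon)$.

The slab meets at most $(1+o(1))\,\mathcal H(\partial H_i\cap B_i)/(\varepsilon^{n-1}\mathcal H(R_i))$ period cells. By (W5) and Fatou's lemma with an integrable majorant, each cell contributes at most $\varepsilon^{n-1}\mathcal H(R_i)$ times the energy of the profile, up to $o(\varepsilon^{n-1})$.

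Together with (6.1) and (6.2), this gives $\limsup F_\varepsilon(u_\varepsilon,v_\varepsilon)\le\mathcal F(y)+C\eta$. ∎

The statements on minima in Theorem 1 follow from parts 1 and 2, since $\inf F_\varepsilon\le F_\varepsilon(u_0,1)\le C$.

**Remark.** In Step 4 we have $\int|e(u_\varepsilon)|^2=O(1/\varepsilon)$. So Theorem 1 is unchanged if a residual stiffness $\kappa_\varepsilon\int|e(u)|^2$, with $0\le\kappa_\varepsilon=o(\varepsilon)$, is added to $F_\varepsilon$.

## 7. The cohesive law: proof of Theorem 2

Take $\Gamma=\emptyset$ and $\Omega=Q$, a unit cube centred at $0$ with two faces orthogonal to $\nu$. Being a Γ-limit, $F$ is lower semicontinuous under convergence in measure.

**Part 1.** Lower semicontinuity of $F$ on the functions $z\mathbf 1_{\{x\cdot\nu>0\}}$ shows that $g$ is lower semicontinuous. By Lemma 2.2, $g$ is therefore continuous. The same lemma gives the upper bound.

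Let $\xi\in S^{n-1}$ with $\xi\cdot\nu>0$. Restrict a profile to lines in direction $\xi$, and use $N(e)\ge c|e\xi\cdot\xi|$. This gives
$$g(z,\nu)\ge(\xi\cdot\nu)\,g_1(c|z\cdot\xi|).$$
For each $\kappa\in(0,1)$ we can choose $\xi$ with $\xi\cdot\nu\ge1-\kappa$ and $|z\cdot\xi|\ge c_\kappa|z|$. With Lemma 2.2, this proves the lower bound and the limit at infinity.

As $t\to0$, the staircases $tz\lfloor L\,x\cdot\nu/t\rfloor$ converge to $L(x\cdot\nu)z$. Hence
$$\bar h(Lz\odot\nu)\le L\liminf_{t\to0}\frac{g(tz,\nu)}t .$$
Divide by $L$, let $L\to\infty$, and use (W3). The opposite inequality follows from $g_1(s)\le\varsigma s$.

**Part 2.** Let $z\ne0$. The vectors $\xi_\pm=(\nu\pm z/|z|)/\sqrt2$ are orthonormal. Take a profile. Along the lines $x=y+t\sqrt2\,\xi_\pm$ with $y\in R$, put $\gamma_\pm=\sqrt{2\mu}\,u\cdot\xi_\pm$ and $\beta_\pm=v$. At almost every point,
$$N(e(u))^2\ge2\mu\sum_\pm(e(u)\xi_\pm\cdot\xi_\pm)^2=\frac12\sum_\pm|\gamma_\pm'|^2,\qquad|\nabla v|^2\ge\frac12\sum_\pm|\beta_\pm'|^2 .$$
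Thus $N(e(u))^q\ge\frac12\sum_\pm|\gamma_\pm'|^q$ for $q=1,2$.

Both parametrizations have unit Jacobian, and each $\gamma_\pm$ changes by $\sqrt\mu|z|$ in absolute value. By periodicity, the energy of the profile is at least $g_1(\sqrt\mu|z|)$. Finally, $N(z\odot\nu)=\sqrt\mu|z|$.

**Part 3.** We open the crack through small cavities, with an incompressible flow around them. Let $\zeta$ go smoothly from $0$ to $1$ on $[-\frac12,\frac12]$, and let $\psi\in C_c^\infty(Q)$ equal $1$ near $0$. The field
$$\zeta(x\cdot\nu)\,\nu+\psi(x)\frac{x}{\mathcal H(S^{n-1})|x|^n}$$
has divergence $\delta_0+\vartheta$, where $\vartheta$ is smooth and $\int_Q\vartheta=0$. Subtract a field in $H^1_0(Q;\mathbb R^n)$ with divergence $\vartheta$, and call the result $\Xi$. Then $\operatorname{div}\Xi=0$ in $Q\setminus\{0\}$, and
$$\int_{Q\setminus B_\kappa}|e(\Xi)|\le C\log(1/\kappa)\quad\text{for }\kappa\le\tfrac14 .$$
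Extend $s\,\Xi\,\mathbf 1_{Q\setminus B_\kappa}$ periodically along $\nu^\perp$, by $s\nu$ above the slab, and by $0$ below it. Call this function $u$. Then $u(k\,\cdot)\to s\nu\mathbf 1_{\{x\cdot\nu>0\}}$ in measure as $k\to\infty$.

On trace-free matrices we have $\bar h\le C_*\sqrt{2\mu}\,|e|$, and always $g\le G_c$. Lower semicontinuity therefore gives
$$g(s\nu,\nu)\le C\sqrt\mu\,s\log(1/\kappa)+C\kappa^{n-1}.$$
Take $\kappa=\sqrt\mu\,s/2$.

**Part 4.** Lower semicontinuity of $F$ on functions $z\mathbf 1_E$ implies that the $1$-homogeneous extension of $g(z,\cdot)$ is convex. This is the standard zigzag argument [AFP, §5.2].

Let $\phi$ be the angle between $z$ and $\nu$, and let $a^2=2+\lambda/\mu$. Then
$$X(\phi):=\frac{N(z\odot\nu)}{s_c}=\frac{\sqrt\mu\,|z|}{s_c}\sqrt{\sin^2\phi+a^2\cos^2\phi}\,.$$
Suppose that $g(z,\nu)=g_1(N(z\odot\nu))$ everywhere. Where $X<1$, convexity requires that $\Psi=2X-X^2$ satisfy
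$$0\le\Psi+\Psi''=2X-X^2+2(1-X)X''-2(X')^2 .$$
At $\tan\phi=a$ we have $|X'|/X=(a^2-1)/(2a)$. Increase $|z|$ so that $X\uparrow1$ at this angle. In the limit the inequality becomes $(a^2-1)^2\le2a^2$, which implies $a^2\le2+\sqrt3$. This contradicts $\lambda>\sqrt3\,\mu$.

So the inequality $g\le g_1(N(z\odot\nu))$ is strict at some point. By continuity, it is strict on an open set. ∎

**Remark.** Linear softening occurs, for example, in Model B with $f(v)=\varsigma v$ and $\omega(t)=t^2$. That zigzagging can lower the one-dimensional law in strength-degradation models is pointed out in [BMMZ].

The mechanism in part 3 is different. If $z=s\nu$, then $N(z\odot\nu')\ge|\nu\cdot\nu'|\,N(z\odot\nu)$ for every $\nu'\in S^{n-1}$. When $g_1$ is concave, no zigzag therefore improves on the flat crack in pure opening. Cavitation nevertheless does, for small openings and large $\lambda/\mu$.
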